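\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\grp}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\title{Random relators, folds, splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a random group in the few-relator model splits as an amalgam of two finitely generated free groups, however many relators it has. We also locate the threshold for Serre's property (FA). With $N$ random relators of length $\ell$, the group splits if $\log N\le c\,\ell^{2/5}$, and it fixes a point in every $\R$-tree on which it acts if $\log N\ge C\ell^{2/5}\log\ell$.
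\end{abstract}

\section{Introduction}

A group has property (FA) if each of its actions on a simplicial tree fixes a point. For a finitely generated group, this means that it does not split as a non-trivial amalgam or HNN extension \cite{Se}. It is natural to ask whether a typical finitely presented group splits.

Fix a set $X$ of $k\ge2$ generators, and let
$$G=\grp{X\mid r_1,\dots,r_N},$$
where the $r_i$'s are independent uniform cyclically reduced words of length $\ell$. If $N<k$, then $G$ maps onto $\Z$, so it splits. Dahmani, Guirardel and Przytycki \cite{DGP} proved that $G$ has (FA), with probability tending to $1$, when $N=\lfloor(2k-1)^{d\ell}\rfloor$ with $d>0$. Clement and Mackay \cite{ClMa} found the threshold for (FA) in a different model, where $\ell$ is fixed and $k\to\infty$.

This leaves open the groups of density $0$, and in particular Gromov's few-relator model \cite{Gr}, in which $N\ge k$ is fixed and $\ell\to\infty$. These groups satisfy small cancellation conditions, so they virtually split \cite{Wi,Ag}. Their boundary is a Menger curve \cite{Ch}, so they do not split over finite or cyclic groups. Small cancellation alone does not settle the matter, since Pride \cite{Pr} constructed small cancellation groups with (FA). To our knowledge, it was not known for any fixed $N\ge k$ whether $G$ itself splits. It does.

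\begin{thm}[see Theorem \ref{split}]\label{few}
Fix $k\ge2$ and $N\ge1$. With probability tending to $1$ as $\ell\to\infty$, the group $G$ is a non-trivial amalgam $G_1*_{G_0}G_2$ of finitely generated free groups.
\end{thm}

The splitting survives when $N$ grows faster than any power of $\ell$, but it disappears well before positive density.

\begin{thm}[Theorems \ref{split} and \ref{fixed}]\label{main}
Fix $k\ge2$. There are $c,C>0$ such that the following hold with probability tending to $1$ as $\ell\to\infty$.
\begin{itemize}
\item If $1\le N\le\exp(c\,\ell^{2/5})$, then $G$ is a non-trivial amalgam $G_1*_{G_0}G_2$ of finitely generated free groups.
\item If $N\ge\exp(C\ell^{2/5}\log\ell)$, every isometric action of $G$ on an $\R$-tree has a global fixed point. In particular, $G$ has \textup{(FA)}.
\end{itemize}
\end{thm}

Thus the threshold is $\exp(\ell^{2/5+o(1)})$. We do not know whether the factor $\log\ell$ is needed. The second assertion extends the theorem of \cite{DGP} to subexponentially many relators and to $\R$-trees.

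Our starting point is the non-splitting principle of Guirardel and Levitt \cite{GL}, which builds on work of Cashen and Manning \cite{CaMa}. They show that the short subwords of a word prevent it from being elliptic in a tree, unless the edge stabilizers are large. They also show, by repeated folding, that large edge stabilizers can overcome this obstruction \cite[Theorem 4.1, Proposition 4.3]{GL}. We play these two phenomena against each other, with no restriction on edge stabilizers:

\medskip
{\it Random relators can be killed by folding a tree, provided that each fold starts at a subword too long to be shared by two relators. Otherwise short subwords already forbid the action.}
\medskip

Here is an informal explanation of the exponent. Draw the graph of the exponent sum of a generator along a relator. In a suitable tree depending on a width $W$, one may start folding the relator at a \emph{double peak}: a maximum of depth $W$ which is attained at two times $W^2$ apart. These subwords distinguish the relators if $W^2\gg\log N$. A relator has about $\ell/W^2$ peaks, and a proportion $1/W$ of them are double, so all relators have double peaks if $\ell/W^3\gg\log N$. The two constraints meet at $W=\ell^{1/5}$.

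The splitting is constructed in Sections \ref{sfold} and \ref{ssplit}. It is shown to be non-trivial by means of the central tree property \cite{BMNVW,GL} and of a small cancellation argument in the style of \cite{AO,MW}. Section \ref{snon} shows that no other tree does much better. As in \cite{Pr,DGP}, we do this by finding a family of sets of words, all of which the relators are likely to meet. The sets themselves are new: they come from a spectral estimate when the action is far from an action on a line, and from a study of peaks when it is close to one.

\section{Notations and conventions}

We write $\F_k$ for the free group on $X$, and $S=X^{\pm1}$. The letters $c,C$ denote positive constants depending only on $k$, which may change from line to line. We always assume that $\ell$ is large.

An isometry $g$ of an $\R$-tree has a translation length $\|g\|$ and a characteristic set (its axis or its fixed set). If the characteristic sets of $g,g'$ are at distance $\delta>0$, then $\|gg'\|=\|g\|+\|g'\|+2\delta$. Finitely many closed subtrees which meet pairwise have a common point (Helly's property). See \cite{CuMo}.

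A \emph{random reduced word} is the Markov chain $s_0,s_1,s_2,\dots$ in which $s_0$ is uniform in $S$ and $s_{n+1}$ is uniform in $S\setminus\{s_n^{-1}\}$. We set $w_n=s_1\cdots s_n$. Both $w_n$ and $w_n^{-1}$ are uniform on the sphere of radius $n$.

We pass to cyclically reduced words as follows.

\begin{rem}\label{compare}
In a uniform cyclically reduced word of length $\ell$, fix $n\le\ell-3$ cyclically consecutive positions. Condition on all letters except those at these positions and at the two adjacent ones. Then the law of the subword of length $n$ lies between $\frac13$ and $3$ times the law of $w_n$. Indeed, each reduced word may be completed in at least $(2k-2)^2$ and at most $(2k-1)^2$ ways.
\end{rem}

We use two classical results.

\emph{Greendlinger's lemma} \cite[Chapter V]{LS}. In a $C'(1/6)$ presentation, a non-empty reduced word representing $1$ contains more than half of a cyclic permutation of some $r_i^{\pm1}$.

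\emph{The lopsided local lemma} \cite{ES}. Let $\mathcal B_1,\dots,\mathcal B_\ell$ be events, each having at most $d$ designated neighbours (including itself). Suppose that each has probability at most $p$ conditionally on the non-occurrence of any set of non-neighbours. If $4dp\le1$, then with probability at least $(1-2p)^\ell$ none of them occurs.

\section{A splitting theorem}\label{sfold}

This section is deterministic. Fix $t\in X$, an even integer $W\ge2$, and set $M=W^2$ and $P=M/4$. The \emph{height} $h:\F_k\to\Z$ is the exponent sum of $t$. We extend it linearly to the edges of the Cayley tree.

A \emph{slab} is a component of $h^{-1}([m,m+W])$, and a \emph{thin slab} is a component of $h^{-1}([m,m+W-1])$, with $m\in\Z$. Each thin slab lies in exactly two slabs. Let $T_0$ be the graph whose vertices are the slabs and thin slabs, with edges given by inclusion. It is the barycentric subdivision of the Bass--Serre tree of the Magnus splitting of $\F_k$, with stable letter $t$ and vertex group
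$$\grp{t^jxt^{-j}: x\in X\setminus\{t\},\ 0\le j\le W}.$$
The quotient $T_0/\F_k$ is a circle with two vertices.

Let $r$ be cyclically reduced, and let $\Lambda$ be its oriented axis in the Cayley tree. For a vertex $v$ of $T_0$, the set $I(v)=v\cap\Lambda$ is connected. For an interval $I\subset\Lambda$, let $Q(I)$ be the set of vertices of $T_0$ which meet $I$. If $I$ is a vertex, $Q(I)$ is a segment of length $2W$. The segments of adjacent vertices intersect, so $Q(I)$ is always a subtree.

\begin{dfn}[Cap]
A slab $v$ is a \emph{cap} if $\Lambda$ enters it and leaves it at its bottom level, and $I(v)$ contains two vertices of its top level at distance at least $M$.
\end{dfn}

\begin{lem}\label{axis}
Assume that all sets $I(v)$ are bounded. Then $r$ is hyperbolic in $T_0$, and its axis is contained in $Q(\Lambda)$. Moreover:
\begin{enumerate}
\item a slab which $\Lambda$ enters at the bottom and leaves at the top lies on the axis;
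\item a cap $v$ lies on the axis, and if $v',v''$ lie on the axis respectively before and after $v$, then $I(v')$ precedes $I(v'')$ and is at distance more than $M$ from it.
\end{enumerate}
\end{lem}

\begin{proof}
The subtree $Q(\Lambda)$ is $r$-invariant and contains no vertex fixed by $r$. This gives the first assertion.

Let $v$ be a slab as in 1 or 2, and let $\Lambda^-$ be the ray of vertices preceding $I(v)$. The subtree $Q(\Lambda^-)$ avoids $v$ and contains the negative end of the axis. It also contains the slab, one level below $v$, which contains the entry edge. So the neighbour of $v$ towards the negative end is the thin slab $v^-\subset v$ which contains the entry point and has the same bottom level as $v$. The neighbour $v^+$ towards the positive end is described similarly, using the exit point. The slab $v$ lies on the axis as soon as $v^-\ne v^+$.

In case 1, $v^-$ and $v^+$ have different levels. In case 2, let $a<b$ be the two top vertices. They belong neither to $v^-$ nor to $v^+$, so $I(v^-)$ precedes $a$ and $I(v^+)$ follows $b$. Thus $v^-\ne v^+$. The subtree $Q([a,\infty))$ contains $v$ but not $v^-$, so it does not contain $v'$. Hence $I(v')$ precedes $a$, and likewise $I(v'')$ follows $b$.
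\end{proof}

\begin{dfn}[Foldable]
The word $r$ is \emph{foldable} if $|r|\ge4M$, all segments $I(v)$ have length at most $|r|/4$, and there are caps $v_1,v_2,v_3$ such that $v_1,v_2,v_3,rv_1$ appear in this order on the axis of $r$ in $T_0$, with consecutive distances less than $\|r\|/2$.
\end{dfn}

\begin{thm}\label{fold}
Let $r_1,\dots,r_N$ be foldable, with $h(r_1)\ne0$. Assume that no word of length $P$ occurs at two different places in the cyclic words $r_i^{\pm1}$. Then $G=\grp{X\mid r_1,\dots,r_N}$ is a non-trivial amalgam $G_1*_{G_0}G_2$ of finitely generated free groups.
\end{thm}

\begin{proof}
We first construct a $G$-tree. Let $r$ be one of the relators. The three caps cut the circle $\mathrm{Axis}(r)/\grp r$ into arcs of even lengths which satisfy the strict triangle inequalities. This circle therefore folds simplicially onto a tripod with leaves $v_1,v_2,v_3$. We call \emph{clusters} the preimages of the vertices of the tripod other than its leaves. A cluster has two or three elements, which are all slabs or all thin slabs. Cyclically consecutive elements of a cluster are separated by a cap.

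We perform these folds in $T_0$, equivariantly and for all relators. In other words, we identify the two segments of the axis which issue from $v_j$ and have the length of the corresponding leg. The result is a tree \cite{BF}, in which each $r_i$ fixes a vertex, corresponding to the centre of its tripod. The normal closure of the relators is generated by elliptic elements, so the quotient by it is again a tree \cite[I.5.4]{Se}. We call it $T$.

The group $G$ acts on $T$ with two orbits of vertices. There is only one orbit of edges. Otherwise $T/G=T_0/\F_k$, and the associated map $\F_k\to\Z$, which is $\pm h$, would factor through $G$. Thus $G=G_1*_{G_0}G_2$, where $G_1$ and $G_2$ stabilize the images of the slab and of the thin slab having $1$ as a bottom vertex.

We show that $G_1$ is free of finite rank and does not contain $t$. The proof for $G_2$ is the same, with thin slabs and with $W-1$ in place of $W$.

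Let $\Sigma$ be the labelled graph with vertices $0,\dots,W$, a $t$-edge from $j$ to $j+1$ for $j<W$, and a loop labelled $x$ at each vertex for each $x\in X\setminus\{t\}$. Every slab is a universal cover of $\Sigma$, with its bottom vertices lying above $0$.

For each cluster of slabs, coming from a relator $r$, take a new copy of the labelled circle $\Lambda/\grp r$. By Lemma \ref{axis}, the segments $I(v)$, for $v$ in the cluster, project to disjoint arcs of this circle. The complementary arcs, which we call \emph{bridges}, have length more than $M=4P$. Glue the circle to $\Sigma$ by the covering maps $I(v)\to\Sigma$. Having done this for all clusters, fold the resulting labelled graph to get a graph $\Theta$. Attach a disc along the image of each circle to get a complex $Y$.

Reading labels defines a homomorphism $\pi_1(Y,0)\to G$, and its image is $G_1$. Indeed, $G_1$ is generated by the image of $\pi_1(\Sigma,0)$ and by the elements $g^{-1}g'$, where $g,g'$ are bottom vertices of slabs representing consecutive elements of a cluster. Such an element is the label of a loop which crosses the corresponding bridge once and otherwise stays in $\Sigma$.

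Let us describe $\Theta$. An end of a bridge either leaves the vertex $W$ with the letter $t$, or leaves $0$ with $t^{-1}$. Neither of these edges exists in $\Sigma$. An oriented edge of $\Lambda$ exits at most one slab, and clusters are disjoint. So different ends of bridges correspond to different places in the cyclic words $r_i^{\pm1}$, and their initial words of length $P$ are different. Folding therefore only identifies initial segments of length less than $P$. In particular, the $2P$-neighbourhood $\Sigma^+$ of $\Sigma$ in $\Theta$ consists of $\Sigma$ and two attached trees, and all vertices at distance at least $P$ from $\Sigma$ have valence $2$.

Each disc has a free edge in the middle of any of its bridges. Hence $\pi_1(Y,0)$ is free of finite rank.

Now let $\gamma$ be a path in $\Theta$ whose label is a subword of a cyclic permutation of some $r_i^{\pm1}$, of length more than $|r_i|/2$. We claim that $\gamma$ runs along the boundary of a disc. A subpath of $\gamma$ contained in $\Sigma$ lifts to a slab, so has length at most $|r_i|/4$. If $\gamma$ were contained in $\Sigma^+$, its length would be at most $|r_i|/4+4P\le|r_i|/2$. So $\gamma$ leaves $\Sigma^+$, and it follows a single bridge for $P$ consecutive edges. The label of these edges occurs at only one place in the relators. Since $\Theta$ is folded, all of $\gamma$ follows the circle containing this bridge. This proves the claim.

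The presentation is $C'(1/6)$. By Greendlinger's lemma and the claim, a non-trivial reduced path in $\Theta$ whose label is trivial in $G$ may be shortened by a homotopy in $Y$ fixing its endpoints. By induction, \emph{every path whose label is trivial in $G$ is closed and null-homotopic in $Y$}. So $G_1\simeq\pi_1(Y,0)$. Also $t\notin G_1$, since otherwise there would be a path from the vertex $1$ to the vertex $0$ of $\Sigma$ with trivial label.

Thus $G_1,G_2$ are proper subgroups, free of finite rank. The group $G_0$ is free. It has finite rank because of the exact sequence $H_2(G)\to H_1(G_0)\to H_1(G_1)\oplus H_1(G_2)$.
\end{proof}

\section{Random walks}

We need standard estimates for heights, uniformly over actions on the line. A homomorphism $\rho:\F_k\to\mathrm{Isom}(\R)$ is \emph{normalized} if $|\rho(s)0|\le6$ for all $s\in S$, and some $g$ with $|g|\le2$ acts as a translation of length $1$. The exponent sum of $t$ is an example. We set $h_n=\rho(w_n)0$.

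\begin{rem}\label{cont}
Given a letter $s$ and $\gamma_1,\dots,\gamma_4\in\F_k$, there is a word $v$ of length $2$ such that the reduced form of each $v\gamma_i$ may follow $s$ in a reduced word. Indeed, at least $9$ words $v$ may follow $s$, and it suffices that $v^{-1}$ be a prefix of no $\gamma_i$.
\end{rem}

\begin{lem}\label{walk}
Let $\rho$ be normalized. There is a martingale $\tilde h_n$ with $|\tilde h_n-h_n|\le C$. Moreover, the following hold for $a,b,n\ge1$, starting from any stopping time and conditionally on the past. They also hold for $-h$.
\begin{enumerate}
\item The probability that $h$ falls by $a$ before rising by more than $b$ is at most $Cb/a$.
\item The probability that $h$ does not rise by more than $6$ during $n$ steps is at most $C/\sqrt n$.
\item The probability that $h$ stays within $a$ of its initial value during $n$ steps is at most $2e^{-cn/a^2}$.
\item The probability that $h$ moves by $a$ or more within $n$ steps is at most $Cn/a^2$.
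\item If $n\ge C$, the probability that $h$ has increased by at least $1$ after $n$ steps is at least $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varepsilon_n=\pm1$ record whether $\rho(w_n)$ preserves orientation. The pair $(s_n,\varepsilon_n)$ is an irreducible Markov chain on $S\times\{1\}$ or $S\times\{\pm1\}$, with uniform stationary measure. The increment $h_n-h_{n-1}=\varepsilon_{n-1}\,\rho(s_n)0$ is a function of this pair. It has stationary mean $0$, by the symmetry $s\mapsto s^{-1}$ in the first case and $\varepsilon\mapsto-\varepsilon$ in the second. Solving the Poisson equation gives a martingale $\tilde h_n=h_n+\psi(s_n,\varepsilon_n)$. Only finitely many chains occur, so $|\psi|\le C$.

Apply Remark \ref{cont} to a fixed large power of $g$. It shows that, from any state, $\tilde h$ moves by at least $1$ within a bounded number $n_0$ of steps with probability at least $c$. So $\tilde h$ has bounded increments, and conditional variance at least $c$ over any $n_0$ steps.

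Let $\tau$ be the time needed to fall by $a$ or rise by more than $b$. Optional stopping for $\tilde h$ gives 1, and optional stopping for its square gives $\E\tau\le Cab$. Taking $a=\sqrt n$ and $b=6$ gives 2. Assertion 3 follows from Markov's inequality applied to successive blocks of length $Ca^2$, and 4 is Doob's inequality. Finally, the increment of $\tilde h$ over $n\ge n_0$ steps has mean $0$, variance at least $cn$, and fourth moment at most $Cn^2$. It therefore exceeds $c\sqrt n$ with probability at least $c$, which gives 5.
\end{proof}

\begin{rem}\label{donsker}
Suppose that $h$ is the exponent sum of $t$, so that its steps are $0$ or $\pm1$. We shall use two more facts.

First, the invariance principle for finite Markov chains applies: for any initial letter, $x\mapsto h_{\lfloor W^2x\rfloor}/W$ converges in law to a Brownian motion of positive variance as $W\to\infty$.

Second, for $a$ large, $h$ falls by $a$ before exceeding its initial value with conditional probability at least $c/a$. To see this, prescribe the first letters to be $xt^{-m}$, with $x\neq t^{\pm1}$ and $m$ a large constant, and then apply optional stopping to $\tilde h$.
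\end{rem}

\section{Splittings of random groups}\label{ssplit}

We now take $W=2\lfloor\ell^{1/5}\rfloor$ in Section \ref{sfold}.

\begin{prop}\label{foldable}
A uniform cyclically reduced word $r$ of length $\ell$ is foldable with probability at least $1-\exp(-c\,\ell^{2/5})$.
\end{prop}

\begin{proof}
A \emph{climb} is a subword along which $h$ rises by $3W$ and is never more than $W$ below its running maximum. Fix a small $\eta>0$, and let $n=\lfloor\eta\ell\rfloor$. We show that the following hold with the required probability, for constants $c_1,C_1$ independent of $\eta$.
\begin{enumerate}
\item[(a)] The first half of $r$ contains $c_1\ell/W^2$ disjoint climbs.
\item[(b)] Each segment of $\Lambda$ of length $2n$ may be cut into at most $C_1n/W^2$ pieces, each contained in a slab.
\item[(c)] Each segment of $\Lambda$ of length $n$ contains $I(v)$, with its entry and exit edges, for some cap $v$.
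\end{enumerate}
By Remark \ref{compare} and a union bound over $\ell$ positions, we may work with a random reduced word.

A block of $W^2$ letters contains a climb with conditional probability at least $c$, by Remark \ref{donsker}. So (a) fails with probability at most $e^{-c\ell/W^2}$. For (b), cut each time the height has moved by $W/2$. By Lemma \ref{walk}(4), each piece has length at least $cW^2$ with conditional probability at least $1/2$. So (b) fails with probability at most $e^{-cn/W^2}$.

For (c), we divide the word into successive \emph{trials}. A trial ends when the height first lies $W+1$ below its maximum since the start of the trial. Measure heights from that start. The trial \emph{succeeds} if its maximum $H$ exceeds $W$ and is attained at two times at least $M$ apart. In this case the slab with levels $[H-W,H]$ containing these two vertices is a cap, which is entered and left during the trial.

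Given $H$ with $W<H\le2W$, consider the following successive events.
\begin{itemize}
\item The trial reaches height $H$.
\item The height falls to $H-W/2$ without exceeding $H$.
\item It stays strictly between $H-W$ and $H$ for $M$ steps, and then reaches $H$ before $H-W$.
\item It falls to $H-W-1$ without exceeding $H$.
\end{itemize}
By Remark \ref{donsker}, their conditional probabilities are at least $c$, $c/W$, $c$ and $c/W$. Different values of $H$ give disjoint events, so a trial succeeds with conditional probability at least $c/W$.

A block of $W^2$ letters contains a fall by $W+1$, hence the end of a trial, with conditional probability at least $c$. Outside an event of probability $e^{-cn/W^2}$, at least $cn/W^2$ trials are therefore completed in $n$ steps. The probability that the first $cn/W^2$ trials all fail is at most $e^{-cn/W^3}$. Since $\ell/W^3\ge\ell^{2/5}/8$, this proves (c).

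We now assume (a), (b), (c). By (c), all segments $I(v)$ have length less than $n\le\ell/4$. In a climb starting at height $0$, and for $1\le m\le W$, consider the slab with levels $[m,m+W]$ which contains the first vertex of height $m+W$. It is entered at the bottom and left at the top, within the climb. So (a) and Lemma \ref{axis} give $\|r\|\ge c_1\ell/W$.

If an interval $I\subset\Lambda$ is contained in a slab, $Q(I)$ has diameter at most $4W$. By (b), caps provided by (c) for adjacent segments of length $n$ are at distance at most $4C_1n/W$ in $T_0$. We choose $\eta$ so that this is less than $\|r\|/6$. Every half-open segment of the axis of length $\|r\|/6$ then contains a cap. Let $v_1$ be any cap, and choose caps $v_2,v_3$ after it at distances in $[\frac13\|r\|,\frac12\|r\|)$ and $[\frac23\|r\|,\frac56\|r\|)$ respectively. These show that $r$ is foldable.
\end{proof}

\begin{thm}\label{split}
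There is $c>0$ such that, if $1\le N\le\exp(c\,\ell^{2/5})$, then with probability tending to $1$ the group $G$ is a non-trivial amalgam $G_1*_{G_0}G_2$ of finitely generated free groups.
\end{thm}

\begin{proof}
We check the hypotheses of Theorem \ref{fold}. If $c$ is small, Proposition \ref{foldable} shows that all relators are foldable with probability tending to $1$. The probability that $h(r_1)=0$ tends to $0$ by the central limit theorem.

The words of length $P$ read at two given places agree with probability at most $C(2k-1)^{-P}$. Indeed, each letter of the later occurrence is then determined by earlier letters, and a reduced word cannot overlap its inverse. There are at most $(2N\ell)^2$ pairs of places, and $P\ge\ell^{2/5}/2$. So for $c$ small there is no repetition, with probability tending to $1$.
\end{proof}

\begin{rem}
The same proof applies to relators of any prescribed lengths between $\ell$ and $2\ell$. So Theorem \ref{few} also holds for relators chosen uniformly among cyclically reduced words of length at most $\ell$, as in \cite{AO}.
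\end{rem}

\section{A non-splitting theorem}\label{snon}

In this section we set
$$W_0=\ell^{1/5},\qquad M=\lceil C_0W_0^2\log\ell\rceil,$$
where the constant $C_0\ge1$ will be fixed in Subsection \ref{sshort}. The probability of a set of cyclically reduced words of length $\ell$ refers to the uniform measure.

\begin{thm}\label{sets}
There is a family $\mathcal F$ of at most $\exp(e^{CM})$ sets of cyclically reduced words of length $\ell$, each of probability at least $e^{-CM}$, with the following property. Whenever $\F_k$ acts on an $\R$-tree $T$ without a global fixed point, some $\mathcal E\in\mathcal F$ contains no word acting trivially on $T$.
\end{thm}

Before proving this, we deduce the second half of Theorem \ref{main}.

\begin{thm}\label{fixed}
There is $C$ such that, if $N\ge\exp(C\ell^{2/5}\log\ell)$, then with probability tending to $1$ every action of $G$ on an $\R$-tree has a global fixed point.
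\end{thm}

\begin{proof}
With the constant of Theorem \ref{sets}, the probability that some $\mathcal E\in\mathcal F$ contains no relator is at most $\exp(e^{CM}-Ne^{-CM})$. This tends to $0$ if $N\ge e^{3CM}$.
\end{proof}

To prove Theorem \ref{sets}, we associate a set $\mathcal E$ to each action, and we check that few different sets arise.

\subsection{The width of an action}

Fix an action on $T$ without a global fixed point. Some element of length at most $2$ is hyperbolic, by Helly's property and the formula for $\|gg'\|$. Choose $g$ with $|g|\le2$ and $\|g\|$ maximal, and rescale $T$ so that $\|g\|=1$. Let $A$ be the axis of $g$, and let
$$J=\bigcap_{|u|\le2}uA .$$
We write $2W\in[0,\infty]$ for the length of $J$, with $W=0$ if $J$ is empty. The first assertion of the next lemma is well known (see \cite{BrFu}).

\begin{lem}\label{width}\
\begin{enumerate}
\item There is $o\in T$ with $d(o,so)\le1$ for all $s\in S$.
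\item If $W<\infty$, there are conjugates $g_1,g_2$ of $g$, of length at most $10$, whose axes have an intersection of length at most $2W+1$.
\item If $W>W_0$, there are an identification of $A$ with $\R$ and a normalized $\rho$ such that $sx=\rho(s)x$ for $x\in J$ and $s\in S$. We may assume that $J=[-W,W]$ if $W<\infty$, and that $J\supset[-\ell^{1/3},\ell^{1/3}]$ if $W=\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\{x:d(x,sx)\le1\}$ is the $\frac{1-\|s\|}2$-neighbourhood of the characteristic set of $s$. These subtrees meet pairwise because $\|ss'\|\le1$. This proves 1.

If $J$ is empty, two of the lines $uA$ are disjoint and 2 holds. Otherwise orient $A$ in the direction of $g$, and write $J=[\alpha,\beta]$. Choose $u,u'$ of length at most $2$ such that $A\cap uA$ has right endpoint $\beta$ and $A\cap u'A$ has left endpoint $\alpha$. Then $A\cap guA$ has right endpoint $\beta+1$. Either one of $A\cap guA$ and $A\cap u'A$ is contained in $[\alpha,\beta+1]$, or $guA\cap u'A=[\alpha,\beta+1]$. This proves 2.

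For 3, let $\rho(s)$ be the isometry of $A$ which agrees with $s$ on $A\cap s^{-1}A\supset J$. Then $\rho(s^{-1})=\rho(s)^{-1}$, so $\rho$ extends to $\F_k$. We first place the origin at the projection of $o$ to $A$. It is within $1/2$ of $o$, so each $s$ moves it by at most $2$. Hence $\bigl||\rho(s)x|-|x|\bigr|\le2$ for all $x\in J$. As $J$ has length more than $2$, this forces $|\rho(s)0|\le2$.

If all $\rho(s)$ are translations, we may move the origin as we wish. Otherwise, let $J_1=\bigcap_{|u|\le1}uA$ have endpoints $\alpha<\beta$, possibly infinite, and set $m=\min(-\alpha,\beta)$. We have
$$J=\{x\in J_1:\rho(s)x\in J_1\text{ for all }s\in S\}.$$
Since some $\rho(s)$ is a reflection, it follows that $[-m+2,m-2]\subset J\subset[-m-2,m+2]$. So either $J=A$, or the midpoint of $J$ is within $2$ of the origin. Moving the origin there gives $|\rho(s)0|\le6$. In all cases $\rho(g)$ agrees with $g$ near the origin, so it is a translation of length $1$.
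\end{proof}

\subsection{Small width}\label{sshort}

Assume $W\le W_0$. We use Haagerup's positive definite kernel \cite{Ha} and Kesten's bound for free groups \cite{Ke} to show that returns near $o$ are rare.

\begin{lem}\label{return}
If $C_0$ is large enough and $j\ge M$, the probability that $d(o,w_jo)\le2$ is at most $\ell^{-3}$.
\end{lem}

\begin{proof}
The map $x\mapsto\mathbf 1_{[o,x]}$ shows that $d$ is the square of a Hilbert distance. By Schoenberg's theorem, there is an orthogonal representation $\pi$ of $\F_k$ on a Hilbert space with a dense span of unit vectors $\xi_x$, $x\in T$, such that $\pi(u)\xi_x=\xi_{ux}$ and $\langle\xi_x,\xi_y\rangle=e^{-d(x,y)}$.

Choose an even integer $n$ with $4W_0+3\le n\le5W_0$. By Lemma \ref{width}(2) and ping-pong, $\Gamma=\grp{g_1^n,g_2^n}$ is free of rank $2$, and there is $b\in T$ with
$$d(b,\gamma b)\ge\bigl(n-2(2W+1)\bigr)|\gamma|_\Gamma\ge|\gamma|_\Gamma\qquad(\gamma\in\Gamma).$$
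Let $\Pi_\Gamma$ be the average of the four operators $\pi(g_i^{\pm n})$. The simple random walk $\gamma_m$ on $\Gamma$ satisfies $\E\,3^{-|\gamma_m|_\Gamma/2}\le(\sqrt3/2)^m$, by induction on $m$. Hence
$$\langle\Pi_\Gamma^m\xi_x,\xi_x\rangle\le e^{2d(x,b)}(\sqrt3/2)^m.$$
The spectral measure of every $\xi_x$ is thus supported in $[-\sqrt3/2,\sqrt3/2]$, and $\|\Pi_\Gamma\|\le\sqrt3/2$.

Let $\Pi$ be the average of the $\pi(s)$, $s\in S$. If $\xi$ is a unit vector with $|\langle\Pi\xi,\xi\rangle|=1-\eta$, there is a sign such that $\|\pi(s)\xi\pm\xi\|^2\le4k\eta$ for all $s$. The words $g_i^{\pm n}$ have even length at most $10n$, so
$$1-\sqrt3/2\le\|\Pi_\Gamma\xi-\xi\|\le20n\sqrt{k\eta}.$$
This shows $\|\Pi\|\le1-c/W_0^2$.

After $m$ steps, the simple random walk on $\F_k$ therefore moves $o$ by at most $2$ with probability at most $e^2(1-c/W_0^2)^m$. This walk hits the sphere of radius $j$ at some time $m\ge j$, and its first hitting point is uniform. Summing over $m\ge j$ bounds the required probability by $CW_0^2e^{-cj/W_0^2}$.
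\end{proof}

Let $B$ be the set of reduced words $u$ with $M\le|u|\le2M+2$ and $d(o,uo)\le2$. Let $\mathcal E$ be the set of cyclically reduced words of length $\ell$ with no subword in $B$. It has probability at least $1/2$, by Lemma \ref{return} and Remark \ref{compare}. There are at most $\exp(e^{CM})$ possibilities for $B$.

Suppose that $r$ acts trivially. Joining the images of $o$ under the successive prefixes of $r$ by geodesics gives a piecewise linear loop $p:[0,\ell]\to T$. Choose real numbers $a<b$ with $p(a)=p(b)$ and $b-a\ge M$, with $b-a$ minimal.

We claim that $b-a\le2M$. Suppose not. If $p$ returns to $p(a)$ at an intermediate time, one of the two resulting loops contradicts minimality. If it does not, it leaves $p(a)$ and comes back along the same germ, because $T$ is a tree. We may then shrink $[a,b]$ slightly, again a contradiction.

The subword of $r$ between $\lfloor a\rfloor$ and $\lceil b\rceil$ thus belongs to $B$, and $r\notin\mathcal E$.

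\subsection{Large width}\label{slarge}

From now on $W>W_0$, and we use $\rho$ from Lemma \ref{width}(3). If $W\ge\ell^{1/3}$, we replace $W$ by $\ell^{1/3}$ and $J$ by $[-\ell^{1/3},\ell^{1/3}]$.

Given a word with prefixes $w_j$, the \emph{window} at time $j$ is $J_j=w_jJ$. We give the point $w_jx\in J_j$ the \emph{height} $\rho(w_j)x$. This identifies $J_j$ with $[h_j-W,h_j+W]$, where $h_j=\rho(w_j)0$. Since $J\cup sJ\subset A$, the union of two consecutive windows is a segment, on which the two height functions agree and define an isometric embedding into $\R$. In particular:
\begin{equation}\label{common}
\text{if $h_i,\dots,h_j$ are all within $W$ of $y$, then $J_i,\dots,J_j$ share their point of height $y$.}
\end{equation}

\begin{rem}\label{count}
For $|u|\le\ell$, the number $\rho(u)0$ is a combination of the $\rho(s)0$ with integer coefficients bounded by $\ell$. The coefficients depend only on $u$ and on which $\rho(s)$ are reflections. Below, we compare such numbers with a bounded list of thresholds. As $\rho$ and the thresholds vary, these comparisons have at most $\exp(C\ell^{2k})\le\exp(e^{CM})$ possible joint outcomes.
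\end{rem}

Suppose first that $W=\ell^{1/3}$. Cut the first $\ell-3$ positions into $q$ blocks, of lengths between $\ell^{3/5}$ and $2\ell^{3/5}$. Let $\mathcal E$ be the set of words such that, on each block, $h$ stays within $W/2$ of its initial value and ends at least $1$ above it. By Lemma \ref{walk}(4,5), each block satisfies this with conditional probability at least $c$. So $\mathcal E$ has probability at least $c^q/3\ge e^{-CM}$. Remark \ref{count} bounds the number of such sets.

For $r\in\mathcal E$, let $z_0,\dots,z_q$ be the centres of the windows at the cutting times. By \eqref{common}, the points $z_{i-1}$ and $z_{i+1}$ lie in the window centred at $z_i$, on opposite sides of $z_i$. The $z_i$ thus lie in order on a geodesic, and $d(z_0,z_q)\ge q$. Since $d(z_q,rz_0)\le18<q$, the word $r$ acts non-trivially.

\subsection{Intermediate width}

It remains to treat the case $W_0<W<\ell^{1/3}$. Here $J$ is the full intersection of the lines $uA$ with $|u|\le2$.

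\subsubsection{Following a point}

Fix $z\in T$. Let $D_j=d(z,J_j)$, and let $x_j\in[0,2W]$ be the distance from the lower end of $J_j$ to the projection of $z$ on $J_j$. Clearly $|D_{j+1}-D_j|\le6$.

\begin{lem}\label{proj}
If $x_j<2W-6$, then $D-x-h$ takes the same value at times $j-1,j,j+1$. If $x_j>6$, the same is true of $D+x+h$. In particular $|x_{j+1}-x_j|\le12$, and $D_{j\pm1}=D_j$ if $6<x_j<2W-6$.
\end{lem}

\begin{proof}
Let $b$ be the upper end of $J_j\cap J_{j\pm1}$, and let $y$ be its height. If $x_j<2W-6$, the projections of $z$ on both windows lie below $b$. So $d(z,b)=D_i+y-(h_i-W+x_i)$ for both $i=j$ and $i=j\pm1$. The second assertion is symmetric.
\end{proof}

Because $T$ branches at both ends of $J$, a random window rarely reaches a prescribed distant point.

\begin{lem}\label{escape}
There is $\theta>0$, depending only on $k$, with the following property. For a random reduced word, conditionally on $s_0$, the probability that $z\in J_j$ is at most $2je^{-\theta D_0}$ for all $j\ge1$.
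\end{lem}

\begin{proof}
We may assume $D_0>0$. Let $R=7+2\sup|\tilde h-h|$, which is bounded in terms of $k$ and so is much smaller than $W$.

Let $p$ be an end of $J$. Some line $uA$ with $|u|\le2$ contains $J$ and separates from $A$ at $p$. The segments $g^nJ$ slide along $A$ by steps of length $1$, and the segments $ug^nJ$ slide along $uA$. The centre of $uJ$ is within $12$ of that of $J$. So there are two elements $\gamma$ of bounded length such that $\gamma J$ is obtained by sliding $J$ towards $p$ by an amount in $[R,R+1]$, one along $A$ and one along $uA$.

Suppose that $y\in T$ projects to the half of $J$ containing $p$. It has the same projection on at least one of these two segments, and this projection is at distance at least $R$ from both ends of that segment. Considering both ends of $J$, we get four elements $\gamma_i$ of bounded length, one of which has this property for any given $y$.

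Let $\delta_n=\min(x_n,2W-x_n)$. At time $n$, choose $v$ as in Remark \ref{cont}, and apply the above to $y=(w_nv)^{-1}z$. This shows that, whatever the past, $\delta$ takes a value at least $R$ within a bounded number of steps with probability at least $c$.

An \emph{excursion} starts at the first available time $\alpha$ with $\delta_\alpha\le6$, and ends at the next time $\beta$ with $\delta_\beta\ge R$. Outside excursions $D$ is constant. Conditionally on the past at time $\alpha$, the duration $\beta-\alpha$ has a uniform exponential tail.

During an excursion, the projection of $z$ stays near one end of the window, say the lower one. Lemma \ref{proj} gives
$$D_\beta-D_\alpha=(x_\beta-x_\alpha)+(h_\beta-h_\alpha)\ge R-6+h_\beta-h_\alpha .$$
By optional stopping for $\tilde h$, the conditional mean of $D_\beta-D_\alpha$ is at least $1$. Also $|D_n-D_\alpha|\le6(\beta-\alpha)$ throughout the excursion. For $\theta$ small enough, the conditional means of $e^{-\theta(D_\beta-D_\alpha)}$ and $e^{6\theta(\beta-\alpha)}$ are therefore at most $1$ and $2$ respectively.

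It follows that the values of $e^{-\theta D}$ at the starts of successive excursions form a supermartingale. By Markov's inequality, $D$ vanishes during the $m$-th excursion with probability at most $2e^{-\theta D_0}$. At most $j$ excursions start before time $j$.
\end{proof}

\subsubsection{Bad positions}

Set $K=\lceil5\theta^{-1}\log\ell\rceil$ and $L=\lceil W^2\log^2\ell\rceil$. Note that $M\le L$ and $4L\le\ell-3$.

Extend a cyclically reduced word $r$ periodically, so that $w_j$, $h_j$ and $J_j$ are defined for all $j\in\Z$. Given a position $i$ and a sign $\sigma$, the forward and backward \emph{profiles} are the sequences $\phi_j=\sigma(h_{i\pm j}-h_i)$, $j\ge0$. We say that a profile is:
\begin{itemize}
\item \emph{slow} if $|\phi_j|\le3W$ for all $j\le L$;
\item \emph{descending} if the first time $f$ with $\phi_f\le-2W+12$ is at most $L$, and $\phi_j\le6$ for $j\le f$;
\item \emph{hesitating} if it is descending and one of the following holds:
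\begin{itemize}
\item[(H1)] $\phi_j\ge-K-6$ for some $j$ with $M\le j<f$;
\item[(H2)] within $L$ steps after $f$, the sequence $\phi-\phi_f$ reaches $W$ before going below $-3K$.
\end{itemize}
\end{itemize}

\begin{dfn}[Bad position]
The position $i$ is \emph{bad} if one of the following holds:
\begin{itemize}
\item[\textup{(B1)}] one of its profiles is slow;
\item[\textup{(B2)}] for some sign $\sigma$, both profiles are descending and one of them is hesitating;
\item[\textup{(B3)}] for some $i-M\le i'<i<i''\le i+M$, the set $J_{i'}\cap J_{i''}$ contains a point at distance exactly $K$ from $J_i$.
\end{itemize}
\end{dfn}

Badness depends only on the $2L$ letters on each side of $i$. Let $\mathcal E$ be the set of cyclically reduced words of length $\ell$ with no bad position. It is determined by $L$, by comparisons as in Remark \ref{count}, and by the set of pairs of words of length at most $M$ which give (B3). So at most $\exp(e^{CM})$ sets arise.

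\begin{lem}\label{lll}
The set $\mathcal E$ has probability at least $e^{-CM}$.
\end{lem}

\begin{proof}
We first estimate the probability that the middle position $i$ of a random reduced word of length $4L$ is bad. All the bounds on one side of $i$ hold conditionally on the other side.

By Lemma \ref{walk}(3), (B1) has probability at most $1/\ell$. The segment $J_{i'}$ contains at most two points at distance exactly $K$ from $J_i$. By Lemma \ref{escape}, (B3) has probability at most $4M^3e^{-\theta K}\le1/\ell$.

By Lemma \ref{walk}(1), a profile is descending with probability at most $C/W$. It is descending and satisfies (H2) with probability at most $(C/W)(CK/W)$.

Suppose that it is descending and satisfies (H1). Then it stays at most $6$ for $M$ steps, which has probability at most $C/\sqrt M$. Moreover, starting from the first time $j\ge M$ with $\phi_j\ge-K-6$, it falls by $W$ before rising by more than $K+12$. This has conditional probability at most $CK/W$.

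Since $W$ and $\sqrt M$ are at least $W_0$, a profile is hesitating with probability at most $CK/(WW_0)$. So (B2) has probability at most $CK/(W^2W_0)$.

We now return to cyclically reduced words, and declare two positions to be neighbours if their cyclic distance is at most $4L+1$. By Remark \ref{compare}, conditionally on any event determined by the badness of non-neighbours, a position is bad with probability at most
$$p=\frac{CK}{W^2W_0}+\frac6\ell .$$
We have $Lp\to0$, and $\ell p\le CK\ell/W_0^3+6\le CM$. The local lemma gives the result.
\end{proof}

\subsubsection{Trivial words have a bad position}

The following lemma completes the proof of Theorem \ref{sets}.

\begin{lem}
If $r$ acts trivially on $T$, it has a bad position.
\end{lem}

\begin{proof}
We may assume that no profile is slow. There is then a first $j>0$ with $|h_j|\ge K$. Let $z$ be the lower end of $J_0$ if $h_j>0$, and its upper end otherwise. By \eqref{common}, $J_j$ shares a neighbourhood of the centre of $J_0$, and it extends at most $W-K$ from this centre in the direction of $z$. So $D_0=0$ and $D_j\ge K$.

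Since $r$ acts trivially, $D$ is $\ell$-periodic. Choose $i$ such that $D_i$ is maximal and $D_{i-1}<D_i$. By Lemma \ref{proj}, the projection of $z$ on $J_i$ is within $6$ of an end. Reversing heights if necessary, we may assume $x_i\le6$. We show that $i$ is bad.

We study the forward profile $\phi_j=h_{i+j}-h_i$; the backward profile is treated in the same way. Write $D'_j=D_{i+j}$ and $x'_j=x_{i+j}$. Let $j_1\le\infty$ be the first time with $x'_{j_1}\ge2W-6$. By Lemma \ref{proj},
\begin{equation}\label{prof}
\phi_j=(D'_j-D_i)-(x'_j-x_i)\le6-x'_j\qquad(0\le j\le j_1).
\end{equation}
So $\phi\le6$ up to time $j_1$, and $\phi_{j_1}\le-2W+12$ if $j_1$ is finite. Since $\phi$ is not slow, it is descending, with $f\le j_1$.

Let $e>0$ be the first time with $D'_e\le D_i-K$. It exists because $D$ is periodic and vanishes at $0$. We claim that $\phi$ is hesitating if $e>M$.

Suppose first that $e\le f$. As $D'$ changes between times $e-1$ and $e$, and $e-1<j_1$, we have $x'_{e-1}\le6$. Then \eqref{prof} gives $\phi_{e-1}\ge-K-6$, which is (H1).

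Suppose now that $e>f$. Then $D'_f>D_i-K$, and \eqref{prof} gives $x'_f\ge2W-12-K$. Let $j_2\le\infty$ be the first time after $f$ with $x'_{j_2}\le6$. For $f\le j\le j_2$, Lemma \ref{proj} and maximality of $D_i$ give
$$\phi_j-\phi_f=(D'_f-D'_j)+(x'_f-x'_j)\ge2W-12-2K-x'_j .$$
The right-hand side is always at least $-3K$, and it is at least $W$ if $j=j_2$. So $\phi-\phi_f$ cannot go below $-3K$ before reaching $W$. It reaches $W$ within $L$ steps, because the profiles at position $i+f$ are not slow. This is (H2), and the claim is proved.

Thus (B2) holds, unless $e\le M$ in both directions. In that case, let $z'$ be the point at distance $K$ from $J_i$ on the segment joining $z$ to $J_i$. The windows $J_i,\dots,J_{i+e-1}$ are at distance more than $d(z,z')$ from $z$, and their union is connected. So they lie in the component of $T\setminus\{z'\}$ which contains $J_i$. The window $J_{i+e}$ meets this component and is at distance at most $d(z,z')$ from $z$, so it contains $z'$. The same holds in the backward direction, and we get (B3).
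\end{proof}

\end{document}
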